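\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[ruled]{algorithm}
\usepackage[noend]{algpseudocode}

\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\LP}{LP}
\newcommand{\eps}{\varepsilon}
\newcommand{\U}{\mathcal{U}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}

\begin{document}
\sloppy
\title{A Constant-Factor Approximation for the Smallest String Attractor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the Smallest String Attractor problem, the input is a text of length~$n$, and the goal is to mark as few positions as possible so that every substring has an occurrence containing a marked position. Kempa and Prezza (STOC'18) introduced the problem as a common core of dictionary compressors. They gave $O(\log n)$-approximation algorithms and left open whether a sublogarithmic ratio is possible.

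We give a deterministic polynomial-time algorithm with a constant approximation ratio, over any alphabet. The proof also shows that the natural linear program has a constant integrality gap. Since the problem has no approximation scheme unless $\mathbf{P}=\mathbf{NP}$, this determines its approximability up to the value of the constant.

The algorithm can be described in the hierarchical graph of substrings, a tool developed for the Shortest Common Superstring problem. A greedy pass from the top level down collapses substrings that a fractional solution covers in nearly the same way. The resulting groups form a partial order of small width, and a single position covers any chain in this order.
\end{abstract}

\section{Introduction}
A \emph{string attractor} of a text~$T$ is a set of positions such that every nonempty substring of~$T$ has an occurrence containing one of them. The size of a smallest attractor is denoted by $\gamma(T)$. Kempa and Prezza~\cite{KP18} show that Lempel--Ziv parsings, grammars, macro schemes, and the run-length Burrows--Wheeler transform all yield attractors of proportional size. Thus, up to a constant factor, $\gamma$ is a lower bound for all these compressors. It has become a standard measure of repetitiveness, with applications to compressed indexing~\cite{NP19}; see the survey~\cite{Nav21}.

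Computing $\gamma$ is $\mathbf{NP}$-hard, and so is approximating it within some constant greater than~$1$~\cite{KP18}. Kempa and Prezza obtain the ratio $O(\log n)$ for texts of length~$n$ and leave open whether $o(\log n)$ can be achieved in polynomial time. Subsequent papers study verification and optimization through set cover~\cite{KPPR18}, exact computation by MAX-SAT solvers~\cite{BGI22}, and the variant where only short substrings have to be covered~\cite{FW24}. To the best of our knowledge, no ratio $o(\log n)$ has been obtained.

The usual way to estimate $\gamma$ is to compare it with another measure, and the standard candidates provably lose a logarithmic factor. From above, Thue--Morse words have attractors of size~$4$~\cite{KMN20}, whereas even their smallest bidirectional macro schemes have size $\Theta(\log n)$~\cite{BFI21}. From below, the substring complexity $\delta$ can be smaller than $\gamma$ by a factor of $\Omega(\log n)$~\cite{KNP23}. We use instead the optimum $\LP(T)$ of the fractional version of the problem.

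\subsection{Our contributions}

\begin{theorem}\label{thm:main}
There are an absolute constant $C$ and a deterministic polynomial-time algorithm that, given a text $T$ over any alphabet, finds an attractor of size at most $C\cdot\LP(T)\le C\cdot\gamma(T)$.
\end{theorem}

The proof gives $C=3\cdot 10^{26}$. We have chosen the parameters for ease of verification, and the bound is of theoretical interest only.

\subsubsection{Attractors in the Hierarchical Graph}
We take our level-by-level view of substrings from the approach to superstrings of Golovnev, Kulikov, Logunov, Mihajlin, and Nikolaev~\cite{GKLMN18}. They work in the \emph{hierarchical graph}, introduced in~\cite{GKM14}, which has one node for each distinct substring. Two of their ideas have analogues in our algorithm. The first is that parts of a solution that meet at a node can be reconnected there, so the way they are joined can be decided at the very end. The second, which underlies their Greedy Hierarchical Algorithm, is to visit the nodes from the longest to the shortest and to add something only when forced to. We use none of their conjectures.

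For attractors, the analogue of the first idea is the following. If $v_1,v_2,\dotsc$ is a sequence of substrings, each occurring in the previous one, then one position covers them all. This remains true even if a given fractional solution covers them in unrelated parts of the text. A partition into the smallest number of such chains can be found exactly, so no loss accumulates over the levels of the graph.

\subsubsection{Overlapping Substrings}
Chains do not account for substrings that overlap without being nested. Such overlaps are a real obstacle. If the occurrences of a letter are sorted by their left and right contexts, then substrings through this letter become axis-parallel rectangles, and hitting rectangles by given points has an unbounded integrality gap~\cite{PT13}.

Attractors have one additional property: the union of two overlapping substrings has to be covered as well. This is a strong restriction when the two substrings are \emph{light}, that is, covered fractionally with almost no surplus. In Section~\ref{sec:alg} we reduce the problem to light substrings. In Sections~\ref{sec:centers} and~\ref{sec:groups} we collapse them into groups. In Section~\ref{sec:width} we show that a few chains suffice for all groups.

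\section{Definitions}
\subsection{Smallest String Attractor Problem}
Let $T$ be a text of length $n$. All substrings below are nonempty, and $[a,b]$ denotes an interval of integers when $a$ and $b$ are positions. For a substring $v$, let $P(v)$ be the set of positions of $T$ that lie in at least one occurrence of~$v$. A set of positions $\Gamma$ \emph{covers} $v$ if it meets $P(v)$, and it is an attractor if it covers all substrings. For example, $\{1,2,3\}$ is a smallest attractor of {\tt banana}.

For $x\in\mathbb{R}_{\ge0}^n$, write $x(P)=\sum_{p\in P}x_p$ and $|x|=\sum_p x_p$. We call $x$ \emph{feasible} for a family of substrings if $x(P(v))\ge1$ for every $v$ in the family. The minimum of $|x|$ over the vectors feasible for all substrings is $\LP(T)$. This linear program has $O(n^2)$ constraints, and $\LP(T)\le\gamma(T)$.

\subsection{Hierarchical Graph}
The nodes of the hierarchical graph of $T$ are its distinct substrings, and level $k$ consists of those of length~$k$. A node of level $k>1$ is joined to its prefix and its suffix of length $k-1$. We do not need the empty string, or the directions and weights of arcs used in~\cite{GKLMN18}. A descending path from $u$ to $v$ exists exactly when $v$ is a substring of~$u$.

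For a set of positions $\Gamma$, let $\U$ be the set of nodes that $\Gamma$ does not cover. Suppose that an occurrence of $u$ and an occurrence of $v$ have a common position, and let $w$ be the string spelled by their union. Every occurrence of $w$ is the union of an occurrence of $u$ and an occurrence of $v$, so
\begin{equation}\label{eq:union}
P(w)\subseteq P(u)\cup P(v)\,.
\end{equation}
In particular, $u,v\in\U$ implies $w\in\U$.

\subsection{Placed Strings and Tokens}
Fix $\Gamma$, the corresponding set $\U$, and a vector $x$ feasible for~$\U$. Throughout the paper,
\[\eps=10^{-6}\,.\]
To compare the weight that $x$ gives to different substrings, we align them on a common line.

A \emph{placed string} $v$ is a string from $\U$ written on an interval $[\ell(v),r(v)]$ of~$\mathbb{Z}$. A \emph{copy} of $T$ is the text written on some interval of length~$n$. A copy \emph{contains} $v$ if it spells $v$ on $[\ell(v),r(v)]$. Several placed strings are \emph{compatible} if one copy contains them all. By~\eqref{eq:union}, if $u$ and $v$ are compatible and their intervals intersect, then their union $u\cup v$ is again a placed string.

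Split the real interval $\Omega=[0,|x|)$ into intervals $\Omega_1,\dotsc,\Omega_n$ of lengths $x_1,\dotsc,x_n$. A \emph{token} is a pair $\tau=(t,\omega)\in\mathbb{Z}\times\Omega$, and its \emph{location} is $\loc(\tau)=t$. If $\omega\in\Omega_p$, the token carries the copy of $T$ whose $p$-th letter is at~$t$. Tokens are ordered lexicographically. The \emph{mass} $\mu$ of a set of tokens is its Lebesgue measure, summed over all locations.

A token \emph{follows} $v$ if its copy contains $v$. It \emph{belongs} to $v$ if it follows $v$ and is located in $[\ell(v),r(v)]$. Let $X(v)$ be the set of tokens belonging to $v$, and put $\mu(v)=\mu(X(v))$. This is the sum of $x(J)$ over all occurrences $J$ of $v$ in~$T$. Hence,
\begin{equation}\label{eq:mass}
\mu(v)\ge x(P(v))\ge1\,,
\end{equation}
and the first inequality is an equality if the occurrences of $v$ are pairwise disjoint. We use the following notation.
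\begin{itemize}
\item For an integer $t$, $L_v(t)$ and $R_v(t)$ are the masses of the tokens of $v$ located strictly to the left and strictly to the right of~$t$.
\item For any token $\tau$, its \emph{rank} $\rho_v(\tau)$ is the mass of the tokens of $v$ smaller than~$\tau$. If $0<\rho_v(\tau)<\mu(v)$, then $\tau$ is located in~$v$.
\item The \emph{distance} $d(u,v)$ is the mass of the symmetric difference of $X(u)$ and $X(v)$. It satisfies the triangle inequality, and $|\rho_u(\tau)-\rho_v(\tau)|\le d(u,v)$ for all~$\tau$.
\end{itemize}

\begin{lemma}\label{lem:split}
Let $u$ and $v$ be compatible, and let $\tau$ be a token located in both. Every token of $u\cup v$ smaller than $\tau$ belongs to whichever of $u,v$ starts first. Every other token of $u\cup v$ belongs to whichever ends last. Ties may be resolved either way.
\end{lemma}
\begin{proof}
A token of $u\cup v$ follows both strings, and in each case it is located in the indicated one.
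\end{proof}

\begin{lemma}\label{lem:compare}
Let $u$ and $v$ be compatible, with $\mu(u),\mu(v)\le1+2\eps$. Let $\tau$ be a token located in both, and put $\theta=\min\{\rho_u(\tau),\rho_v(\tau)\}$ and $\eta=|\rho_u(\tau)-\rho_v(\tau)|$.
\begin{enumerate}
\item[(a)] If $\ell(u)\le\ell(v)$, then $\mu(X(u)\cap X(v))\ge\theta-L_u(\ell(v))-2\eps$.
\item[(b)] If $\ell(u)\le\ell(v)$, then $L_v(t)\le L_u(t)+\eta+2\eps$ for all $t\le\loc(\tau)$.
\item[(c)] If $r(u)\ge r(v)$, then $R_v(t)\le R_u(t)+\eta+2\eps$ for all $t\ge\loc(\tau)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:split}, the tokens of $u\cup v$ smaller than $\tau$ have mass at most $\theta+\eta$, and the others have mass at most $1+2\eps-\theta$. Since $\mu(u\cup v)\ge1$, these two masses are at least $\theta-2\eps$ and $1-\theta-\eta$, respectively.

Let $\ell(u)\le\ell(v)\le t\le\loc(\tau)$. The tokens of $u\cup v$ to the left of $t$ have mass at most $L_u(t)$. So those smaller than $\tau$ and located at $t$ or later have mass at least $\theta-2\eps-L_u(t)$, and they belong to both strings. For $t=\ell(v)$, this is~(a). Subtracting this mass from $\rho_v(\tau)\le\theta+\eta$ gives~(b), which is trivial for $t<\ell(v)$.

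Similarly, for $\loc(\tau)\le t\le r(v)\le r(u)$ we get
$R_v(t)\le(1+2\eps-\theta)-(1-\theta-\eta-R_u(t))$. This is~(c), which is trivial for $t>r(v)$.
\end{proof}

\section{Hierarchical Rounding Algorithm}\label{sec:alg}
The algorithm repeats one step.
\begin{quote}
Cover the substrings whose constraints are almost tight. All remaining constraints have slack, so scale the fractional solution down.
\end{quote}
Call a string $v\in\U$ \emph{light} if its occurrences in $T$ are pairwise disjoint and $x(P(v))<1+\eps$. By~\eqref{eq:mass}, a light string has $1\le\mu(v)<1+\eps$. Sections~\ref{sec:centers}--\ref{sec:width} are devoted to the following statement.

\begin{theorem}\label{thm:round}
Given $\Gamma$ and a rational vector $x$ feasible for $\U$, one can find in polynomial time at most $296\,\eps^{-3}|x|$ positions that cover all light strings.
\end{theorem}

Algorithm~\ref{alg:main} shows the whole procedure. Lines~\ref{line:first}--\ref{line:last} are the algorithm of Theorem~\ref{thm:round}.

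\begin{algorithm}[ht]
\caption{Hierarchical Rounding Algorithm}\label{alg:main}
\hspace*{\algorithmicindent}\textbf{Input:} text $T$.\\
\hspace*{\algorithmicindent}\textbf{Output:} an attractor of $T$.
\begin{algorithmic}[1]
\State $\Gamma\gets\emptyset$, $x\gets$ an optimal fractional solution
\While{$\Gamma$ is not an attractor}
\State\label{line:first} assign centers to the light strings, from the top level down (Section~\ref{sec:centers})
\State collapse the light strings into groups (Section~\ref{sec:groups})
\State\label{line:last} partition the groups into the fewest chains, and add one position per chain to $\Gamma$
\State $x\gets x/(1+\eps)$
\EndWhile
\State return $\Gamma$
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider an iteration that starts with $x$ feasible for $\U$, and let $v\in\U$ satisfy $x(P(v))<1+\eps$. Take a longest substring $w$ with $P(w)\subseteq P(v)$. Then $w\in\U$. If two occurrences of $w$ intersected, their union would be a longer such substring by~\eqref{eq:union}. So $w$ is light. The iteration covers $w$, and therefore it covers~$v$. It follows that $x/(1+\eps)$ is feasible for the strings that remain uncovered.

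Initially $|x|\le n$, and $|x|\ge1$ as long as $\U$ is nonempty. Thus, there are $O(\log n)$ iterations, and all numbers have polynomial bit length. The output has size at most
\[296\,\eps^{-3}\LP(T)\sum_{k\ge0}(1+\eps)^{-k}\le300\,\eps^{-4}\LP(T)\,.\qedhere\]
\end{proof}

\section{Greedy Selection of Centers}\label{sec:centers}
We now assign to every light string a nearby light string, its \emph{center}. We need strings that are very close to each other to have only a constant number of centers in total. The assignment specifies the position of the center relative to the string, so every placed light string $v$ gets a placed center $s(v)$.

\begin{theorem}\label{thm:centers}
Centers can be assigned in polynomial time so that the following holds.
\begin{enumerate}
\item[(a)] $d(v,s(v))\le0.045$ for every placed light string $v$.
\item[(b)] For every placed string $w$, the placed light strings $v$ with $d(v,w)\le0.001$ have at most $18/\eps$ distinct placed centers.
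\end{enumerate}
\end{theorem}

We first describe the assignment and prove one auxiliary fact. Let $s$ and $v$ be placed light strings. A \emph{left guard} for them is a placed string $z$, not necessarily light, such that
\begin{itemize}
\item $z$, $s$, and $v$ are compatible, and $|z|\le\max\{|s|,|v|\}$;
\item the interval of $z$ contains $\ell(s)$ and $\ell(v)$, and $L_z(\max\{\ell(s),\ell(v)\})\le0.01$.
\end{itemize}
A \emph{right guard} satisfies the first condition, contains $r(s)$ and $r(v)$, and has $R_z(\min\{r(s),r(v)\})\le0.01$. We call $s$ and $v$ \emph{adjacent} if they have a left guard, a right guard, and a token $\tau$ with
\begin{equation}\label{eq:rank}
\rho_s(\tau),\rho_v(\tau)\in[1/3,2/3]\qquad\text{and}\qquad|\rho_s(\tau)-\rho_v(\tau)|\le\eps\,.
\end{equation}
Adjacency is symmetric, and every placed light string is adjacent to itself. It can be tested in polynomial time: there are polynomially many candidate guards, and ranks are piecewise linear with polynomially many pieces. Centers are chosen by the following rule.
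\begin{quote}
Visit the light strings level by level, from the top. If the current string is adjacent to some placement of an existing center, assign it to one such placed center. Otherwise, make it its own center.
\end{quote}
Thus, $|s(v)|\ge|v|$, and the guards of $v$ and $s(v)$ are no longer than $s(v)$. This will let us reuse them as guards for a pair of centers. The argument is in the spirit of the Besicovitch covering theorem~\cite{Bes45}, where choosing larger sets first leads to bounded overlap.

\begin{lemma}\label{lem:guards}
Let $s$ and $v$ be adjacent, with $|s|\ge|v|$, left guard $z$, and right guard $z'$. Then there is a set $Y\subseteq X(s)\cap X(v)$ of mass at least $0.98-\eps$ whose tokens follow both $z$ and~$z'$.
\end{lemma}
\begin{proof}
The guard $z$ starts no later than $s$ and is no longer, so $r(z)\le r(s)$. Put $t=\max\{\ell(s),\ell(v)\}$. The tokens of $z\cup s$ to the left of $t$ belong to $z$, so they have mass at most $0.01$. By~\eqref{eq:mass}, the other tokens of $z\cup s$ have mass at least $0.99$. They belong to $s$, follow $z$, and are located at $t$ or later. Symmetrically, tokens of $s$ of mass at least $0.99$ follow $z'$ and are located at $\min\{r(s),r(v)\}$ or earlier.

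Let $Y$ be the intersection of these two subsets of $X(s)$. Then $\mu(Y)\ge1.98-(1+\eps)$. The string $v$ agrees with each of $z,s,z'$ and lies in the union of their intervals, so the tokens of $Y$ follow~$v$. They are also located in~$v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:centers}]
Lemma~\ref{lem:guards} gives $d(v,s(v))\le0.04+4\eps$, which proves~(a).

Suppose that (b) fails. Take more than $18/\eps$ strings $v_i$ with $d(v_i,w)\le0.001$ and distinct placed centers $s_i$. Let $z_i$, $z_i'$, $\tau_i$ witness the adjacency of $s_i$ and $v_i$, and let $Y_i$ be given by Lemma~\ref{lem:guards}. The tokens of $w$ with ranks between $0.4$ and $0.6$ have mass $0.2$, while $\mu(X(w)\setminus Y_i)\le0.021+2\eps$. Hence, one of these tokens, say $p$, lies in at least half of the sets $Y_i$. Keep only the indices with $p\in Y_i$. More than $9/\eps$ of them remain. All remaining strings $v_i,s_i,z_i,z_i'$ are compatible, as $p$ follows them. Also, $\rho_{s_i}(p)\in[0.35,0.65]$ by~(a).

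Let $\alpha$ and $\beta$ be the smallest and the largest of the left ends $\ell(v_i)$. The \emph{left type} of $i$ records whether $\ell(s_i)<\alpha$, $\alpha\le\ell(s_i)\le\beta$, or $\ell(s_i)>\beta$. We claim that two centers $s_i,s_j$ of the same left type have a left guard. Assume $\ell(s_i)\le\ell(s_j)$.
\begin{itemize}
\item \emph{Both start before $\alpha$.} Then $\ell(s_i)\le\ell(s_j)<\ell(v_i)$, and $z_i$ is a guard, since $|z_i|\le|s_i|$.
\item \emph{Both start after $\beta$.} Then $\ell(v_j)<\ell(s_i)\le\ell(s_j)$, and $z_j$ is a guard, since $|z_j|\le|s_j|$.
\item \emph{Both start in $[\alpha,\beta]$.} We show that $s_i$ itself is a guard. Let $v_a$ start at $\alpha$, and let $v_b$ start at~$\beta$. Any two of $v_a,v_b,v_i$ are at distance at most $0.002$. Therefore, $L_{v_a}(\beta)\le0.002$. By~\eqref{eq:rank}, the token $\tau_i$ is located in $s_i$, $v_a$, and $v_b$, and its ranks in $v_a$ and $s_i$ differ by at most $0.002+\eps$. In particular, $\beta\le\loc(\tau_i)\le r(s_i)$. Lemma~\ref{lem:compare}(b) for $v_a$ and $s_i$ gives $L_{s_i}(\beta)\le0.004+3\eps<0.01$, as required.
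\end{itemize}
Define right types in the same way. By the mirror argument with Lemma~\ref{lem:compare}(c), two centers of the same right type have a right guard.

There are at most $9/\eps$ combinations of a left type, a right type, and a value of $\lfloor\rho_{s_i}(p)/\eps\rfloor$. So two distinct placed centers $s_i,s_j$ agree in all three. They are adjacent, with $\tau=p$ in~\eqref{eq:rank}. If they are different strings, the one visited later would not have become a center. If they are two placements of one string, the copy of $T$ carried by $p$ has two intersecting occurrences of a light string. Both cases are impossible.
\end{proof}

\section{Collapsing Light Strings into Groups}\label{sec:groups}
\subsection{Classes, Rows, and Columns}
Fix a placement of each center $s$ and a token $m$ with $\rho_s(m)=1/2$. Place the strings assigned to $s$ accordingly. By Theorem~\ref{thm:centers}(a), each such string $v$ has $\rho_v(m)\in[0.45,0.55]$, so it contains $\loc(m)$. A \emph{class} consists of the strings with the same center and the same value of $\lfloor\rho_v(m)/\eps\rfloor$. A center has at most $1/\eps$ classes.

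Two members of a class are at distance less than $1$, so they share a token and are compatible. Hence, the union of any nonempty set of members is a placed string: it is the union of a member that starts first and a member that ends last. All these unions lie inside the union of the whole class, so they are compatible with each other.

We split each class into \emph{rows} $1,2,\dotsc$ by left ends. To form row $j$, take a member $y_j$ with the smallest left end among those not yet in a row. Let $b_j$ be the largest integer with $L_{y_j}(b_j)\le10\eps$. Row $j$ consists of all remaining members $v$ with $\ell(v)\le b_j$. Note that $\ell(y_j)\le b_j\le\loc(m)$. Symmetrically, starting from the largest right end, we split the class into \emph{columns} $1,2,\dotsc$, with thresholds $c_1>c_2>\dotsb\ge\loc(m)$.

A \emph{group} is a nonempty intersection of a row $j$ and a column $i$ of one class. Its \emph{hull} is the union of its members. Its \emph{core} is the part of the hull on $[b_j,c_i]$. Every member of the group contains the core.

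\begin{lemma}\label{lem:groups}
Consider a group in row $j$, with hull $u$ and core on $[b,c]$.
\begin{enumerate}
\item[(a)] $\mu(u)\le1+2\eps$, $L_u(b)\le14\eps$, and $R_u(c)\le14\eps$.
\item[(b)] Let $u'$ be the hull of a group in row $j'$ of the same class. If $j'>j$, then $\ell(u')>b$. If $j'\ge j+2$, then $L_u(\ell(u'))>6\eps$. The mirror statements hold for columns.
\end{enumerate}
\end{lemma}
\begin{proof}
For a number $\theta$ depending only on the class, every member $v$ satisfies
\[\rho_v(m)\le\theta+\eps\qquad\text{and}\qquad\mu(v)-\rho_v(m)\le1+\eps-\theta\,.\]
By Lemma~\ref{lem:split}, every union of members satisfies the same inequalities. Its mass is thus at most $1+2\eps$, and by~\eqref{eq:mass} the rank of $m$ in it is within $\eps$ of $\theta$. So Lemma~\ref{lem:compare} applies to any two such unions, with $\tau=m$ and $\eta\le2\eps$.

Since $\ell(y_j)\le\ell(u)$, we get $L_u(b)\le L_{y_j}(b)+4\eps\le14\eps$. The first statement of (b) holds by construction. If $j'\ge j+2$, then $\ell(u)<\ell(y_{j+1})$ and $b_{j+1}<\ell(u')\le\loc(m)$, so
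\[10\eps<L_{y_{j+1}}(\ell(u'))\le L_u(\ell(u'))+4\eps\,.\]
The statements about right ends follow in the same way from Lemma~\ref{lem:compare}(c).
\end{proof}

\subsection{Chains of Groups}\label{sec:chains}
For distinct groups $g$ and $g'$, possibly from different classes, write $g'\prec g$ if the hull of $g'$ is a substring of the core of~$g$. This is a strict partial order. Indeed, if $g'\prec g$ and $g\prec g'$, then both hulls and both cores are the same string. That string would be a member of both groups, while each light string is in exactly one group. Transitivity now follows from that of the substring relation.

One position covers all members of a chain $g_1\succ\dotsb\succ g_k$. To find it, take any occurrence of the hull of $g_1$ in~$T$. Inside its core take an occurrence of the hull of $g_2$, and so on. Any position in the last core lies in all the chosen cores, and hence in an occurrence of every member of every~$g_i$.

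By Dilworth's theorem~\cite{Dil50}, the minimum number of chains that partition a finite partial order equals its \emph{width}, the maximum size of an antichain. Such a partition can be found in polynomial time by bipartite matching~\cite{Ful56}. Theorem~\ref{thm:round} therefore follows from the bound in the next section.

\section{Proof of the Width Bound}\label{sec:width}
\begin{theorem}\label{thm:width}
Every antichain $\mathcal A$ of groups has size at most $296\,\eps^{-3}|x|$.
\end{theorem}

We will charge each group either to tokens at its left end or to tokens near its right end. If both kinds are shared with many other groups, then one of these groups lies in the core of another. Before giving the proof, we thin out the antichain and establish two claims.

Suppose that a group of $\mathcal A$ in row $j$ and column $i$ is neither the last group of $\mathcal A$ in its row nor the first in its column. Then $\mathcal A$ contains groups $(j,i')$ and $(j',i)$ of this class with $i'>i$ and $j'<j$. By Lemma~\ref{lem:groups}(b), $(j,i')\prec(j',i)$, a contradiction. Thus, at least half of the groups of $\mathcal A$ lie in pairwise distinct rows, or at least half lie in pairwise distinct columns.

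The only properties of the construction used below are Theorem~\ref{thm:centers}(b), Lemma~\ref{lem:groups}, the bound on the number of classes per center, and the fact that members lie between the core and the hull. They are all preserved when the text is reversed. So we may assume the case of rows. Keeping the more frequent parity of the row number, we obtain $\mathcal B\subseteq\mathcal A$ with $|\mathcal B|\ge|\mathcal A|/4$ in which the row numbers of any two groups of one class differ by at least~$2$.

A \emph{placed group} is a group of $\mathcal B$ shifted by an arbitrary integer, together with its members, core, and center. We use the same letter for a placed group and its hull, and write $[b(u),c(u)]$ for the interval of the core of~$u$. Since $\mathcal B$ is an antichain, we have:
\begin{equation}\label{eq:anti}
\text{no placed group lies inside the core of another placed group compatible with it.}
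\end{equation}
For two shifts of the same group, this holds because a core is no longer than its hull.

Distinct placed groups are \emph{relatives} if they come from the same class by the same shift. If $u$ and $u'$ are relatives and $u$ is in the earlier row, then Lemma~\ref{lem:groups}(b) gives
\begin{equation}\label{eq:relatives}
\ell(u')>b(u)\qquad\text{and}\qquad L_u(\ell(u'))>6\eps\,.
\end{equation}
Put $K=37/\eps^2$.

\begin{claim}\label{claim:relatives}
Let $w$ be a placed group. Among any $K$ placed groups $u$ with $\mu(X(u)\cap X(w))\ge1-100\eps$, there are three pairwise relatives.
\end{claim}
\begin{proof}
Choose a member $v$ of each $u$. It contains the core of $u$, so $\mu(X(u)\setminus X(v))\le28\eps$ by Lemma~\ref{lem:groups}(a). Thus, $\mu(X(v)\cap X(w))\ge1-128\eps$ and $d(v,w)\le259\eps<0.001$. By Theorem~\ref{thm:centers}(b), the chosen members have at most $18/\eps$ placed centers. Each center has at most $1/\eps$ classes, and $K>2\cdot18/\eps^2$.
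\end{proof}

The \emph{head} of a placed group $u$ is the set of its tokens of rank less than $\eps$. Its \emph{band} is the set of its tokens of rank in $[1-20\eps,1-19\eps)$. Both have mass $\eps$. By Lemma~\ref{lem:groups}(a), every band token is located in the core.

\begin{claim}\label{claim:main}
No placed group $w$ has both of the following:
\begin{enumerate}
\item[(i)] a head token $p$ that is in the heads of $K$ other placed groups ending no later than $w$;
\item[(ii)] a band token $q$ that is in the bands of $K$ other placed groups starting no later than $w$.
\end{enumerate}
\end{claim}
\begin{proof}
Suppose that $w$ has both, and note that $p<q$. We use (i) to find a group $a$ that ends before $\loc(q)$. Then we use (ii) to find a group whose core contains~$a$.

Let $u$ be one of the groups in~(i). By Lemma~\ref{lem:split}, the tokens of $u\cup w$ smaller than $p$ have mass less than $\eps$. The others have mass more than $1-\eps$ and belong to~$w$. As $\mu(w)\le1+2\eps$, all tokens of $w$, except for mass at most $3\eps$, follow $u$ and are not smaller than~$p$. If $r(u)\ge\loc(q)$, then those of them that are smaller than $q$ belong to $u$, and so $\mu(X(u)\cap X(w))\ge1-23\eps$.

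If this held for all groups in~(i), Claim~\ref{claim:relatives} would give two relatives $u,u'$ among them, with $u$ in the earlier row. Since $p$ is located in $u'$, \eqref{eq:relatives} would imply $\rho_u(p)\ge L_u(\ell(u'))>6\eps$, although $p$ is in the head of~$u$. Hence, some group $a$ in~(i) has $r(a)<\loc(q)$. We record two properties of $a$, valid for every group $u$ in~(ii).
\begin{enumerate}
\item[(A)] \emph{If $\mu(X(u)\cap X(w))>3\eps$, then $u$ and $a$ are compatible.} Indeed, one of these common tokens follows~$a$.
\item[(B)] \emph{If $u$ and $a$ are compatible and $L_u(\ell(w))>3\eps$, then $\ell(a)>\ell(u)$.} The token $p$ is located in both $a$ and $u$, and $r(a)<r(u)$. If $\ell(a)\le\ell(u)$, then Lemma~\ref{lem:split} gives
\[1\le\mu(a\cup u)\le\rho_a(p)+\mu(u)-\rho_u(p)<1+3\eps-L_u(\ell(w))<1\,.\]
\end{enumerate}
We now consider two cases.

\begin{description}
\item[Case 1:] \emph{some group $u$ in (ii) has $L_u(\ell(w))>20\eps$.}
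Then $b(u)<\ell(w)$ by Lemma~\ref{lem:groups}(a). The groups $u$ and $w$ share $q$, so they are compatible, and \eqref{eq:anti} gives $r(w)>c(u)$.

By Lemma~\ref{lem:split}, the tokens of $u\cup w$ that are not smaller than $q$ have mass at least $1-\rho_u(q)>19\eps$. Those located after $r(w)$ belong to $u$ and have mass at most $R_u(c(u))\le14\eps$. The rest have mass more than $5\eps$. They belong to $w$ and follow $u$, and one of them also follows~$a$. So $u$ and $a$ are compatible, and by~(B), $a$ lies inside~$u$.

The tokens of $u$ located in $[b(u),\ell(w)-1]$ have mass more than $20\eps-14\eps$. If $\ell(a)\le b(u)$, they would all belong to $a$ and be smaller than $p$, whereas $\rho_a(p)<\eps$. Thus, $b(u)<\ell(a)\le r(a)<\loc(q)\le c(u)$, which contradicts~\eqref{eq:anti}.

\item[Case 2:] \emph{every group $u$ in (ii) has $L_u(\ell(w))\le20\eps$.}
Lemma~\ref{lem:compare}(a) with $\tau=q$ gives $\mu(X(u)\cap X(w))\ge1-42\eps$ for each of them. By~(A), each is compatible with~$a$. By Claim~\ref{claim:relatives}, three of them are relatives. Call them $u_0,u_1,u_2$, in the order of their rows.

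Since $\ell(u_2)\le\ell(w)$, \eqref{eq:relatives} gives $L_{u_1}(\ell(w))>6\eps$. By~(B) and~\eqref{eq:relatives}, $\ell(a)>\ell(u_1)>b(u_0)$. Also, $r(a)<\loc(q)\le c(u_0)$. So $a$ lies in the core of $u_0$, which again contradicts~\eqref{eq:anti}.\qedhere
\end{description}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
Properties (i) and (ii) do not depend on the shift of~$w$. Let $\mathcal B_1$ and $\mathcal B_2$ consist of the groups of $\mathcal B$ that fail (i) and (ii), respectively. By Claim~\ref{claim:main}, $\mathcal B=\mathcal B_1\cup\mathcal B_2$.

A token is in the heads of at most $K$ placed groups from $\mathcal B_1$, since otherwise one of them that ends last would satisfy~(i). We integrate this bound over the tokens located at $0$, whose total mass is~$|x|$. For a fixed group, the mass of its head tokens at $0$, summed over all shifts, equals the mass $\eps$ of its head. Therefore, $\eps|\mathcal B_1|\le K|x|$. The same argument with bands and a group that starts last gives $\eps|\mathcal B_2|\le K|x|$. Altogether,
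\[|\mathcal A|\le4|\mathcal B|\le8K|x|/\eps=296\,\eps^{-3}|x|\,.\qedhere\]
\end{proof}

This completes the proofs of Theorems~\ref{thm:round} and~\ref{thm:main}.

\section{Further Directions and Open Problems}
The main remaining question is the value of the best ratio. We do not expect our constant to be close either to it or to the true integrality gap.

\subsection{Faster Algorithms}
Algorithm~\ref{alg:main} solves a linear program and inspects all substrings. The texts used in compressed indexing are far too long for this. Can a constant ratio be achieved in near-linear time, or by a combinatorial pass over a compact version of the hierarchical graph?

\subsection{Related Covering Problems}
\begin{description}
\item[Other families of substrings.] Theorem~\ref{thm:round} holds for every $\Gamma$. So the same algorithm, started from an optimal fractional cover of $\U$, completes any given set of positions to an attractor within the factor $C$ of the cheapest completion. In contrast, the proof does not apply to $k$-attractors~\cite{KP18}, where only substrings of length at most $k$ have to be covered: a union of two such substrings may be too long.
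\item[Other measures of repetitiveness.] A bidirectional macro scheme yields an attractor, but it also has to satisfy an acyclicity condition. Can the hierarchical graph be used to approximate the smallest such scheme within a factor of $o(\log n)$?
\end{description}

\end{document}
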